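\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{A New Inapproximability Bound for the\\ Metric Traveling Salesman Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The metric Traveling Salesman Problem (TSP) asks for a shortest round trip through cities whose distances are symmetric and obey the triangle inequality. A trip within a factor of $3/2$ of the optimum can be found in polynomial time, while a factor below $111/110$ is known to be $NP$-hard. We show that the factor $68/67$ is $NP$-hard, and that the factor $38/37$ cannot be achieved unless $NP=RP$. The first bound also improves the bound of $75/74$ for the asymmetric problem. The proofs split a tour into an even subgraph and a set of doubled edges, and use the degree parity at Steiner nodes to encode linear equations.

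\medskip\noindent
\textbf{Keywords:} Traveling Salesman Problem, Graphical TSP, Steiner Node, Parity, Hardness of Approximation
\end{abstract}

\section{Introduction}

How well the metric Traveling Salesman Problem (TSP) can be approximated is a long-standing question. Christofides \cite{Chr} and Serdyukov \cite{Ser} achieved the ratio $3/2$, which Karlin, Klein, and Oveis Gharan \cite{KKO} lowered by a very small constant.

Papadimitriou and Yannakakis \cite{PY} showed that the problem is MAX SNP-hard, and Engebretsen \cite{Eng} gave the first explicit hardness ratio, $5381/5380$. Later came $220/219$ from Papadimitriou and Vempala \cite{PV}, $185/184$ from Lampis \cite{Lam}, $123/122$ from Karpinski, Lampis, and Schmied \cite{KLS}, and $117/116$ from Chleb\'ik and Chleb\'ikov\'a \cite{CC}. The best bound we know of is $111/110$, due to Nagda, Raghavan, and Thakurta \cite{NRT}. The recent reductions start from linear equations modulo two. They spend part of the tour on a gadget for each equation, and the rest on an expanding graph, called an amplifier, that keeps the copies of each variable consistent.

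Carr and Simonetti \cite{CS}, in formulating the Graphical TSP as an integer program, write a tour as $x=y+2z$. Parity is then a condition on $y$ alone, and $z$ only has to complete $y$ to a connected graph. This paper will use that division to prove hardness. The parity of $y$ at a Steiner node of degree three is already a linear equation, so one node can replace the equation gadget, while the cost of $z$ helps keep the variables consistent. Together with a weaker requirement on the amplifiers, this gives the ratio $68/67$ (Theorem~\ref{main}). A randomized reduction needs no amplifiers and gives $38/37$ (Theorem~\ref{random}).

\section{Basic Formulations}

Graphs may have parallel edges, and we will use the following notation:
\[
\begin{array}{rl}
c_e & \mbox{: The length of edge $e$.}\\
x_e & \mbox{: The number of times a tour traverses edge $e$.}\\
T & \mbox{: The length of a shortest tour.}\\
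\F & \mbox{: The integers modulo two.}\\
m & \mbox{: The number of equations in a linear system over $\F$.}\\
d_v & \mbox{: The number of equations that contain the variable $v$.}
\end{array}
\]

\subsection{Metric TSP with Steiner Nodes}

We describe instances in the form introduced by Cornu\'ejols, Fonlupt, and Naddef \cite{CFN}. The nodes of a connected graph $G$ with nonnegative edge lengths are divided into \emph{cities} and \emph{Steiner nodes}. A \emph{tour} is a nonnegative integer vector $x$ on the edges that has even degree at every node, and whose support is connected and contains every city. Its length is $\sum_e c_ex_e$.

By Euler's theorem, $T$ is the optimum of the metric TSP on the cities under shortest path distances in $G$. (Cities at distance zero may be identified.) Following \cite{CS}, we write
\begin{equation}\label{split}
x_e=y_e+2z_e,\qquad y_e\in\{0,1\},\quad z_e\in\mathbb{Z}_{\ge0}.
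\end{equation}
The vector $y$ has even degree at every node, and an edge of the support with $y_e=0$ costs at least $2c_e$.

\subsection{Linear Equations Modulo Two}

Our starting point is H\aa stad's theorem \cite{Has}, in the bounded occurrence form that is also used in \cite{PV,KLS}.

\begin{theorem}[H\aa stad]\label{hastad}
For every $\eps\in(0,\frac14)$ there is a constant $B$ with the following property. Given $m$ linear equations over $\F$, each in three distinct variables, with $d_v\le B$ for all $v$, it is $NP$-hard to distinguish between these cases:
\begin{itemize}
\item YES: some assignment violates at most $\eps m$ equations.
\item NO: every assignment violates at least $(\frac12-\eps)m$ equations.
\end{itemize}
\end{theorem}

By listing each equation twice and doubling $B$, we may assume that every $d_v$ is positive and even. There are at most $3m$ variables. We will also need to know that in a NO instance the violated equations are spread evenly over the variables.

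\begin{theorem}\label{spread}
For every assignment $\beta$ to a NO instance, there is a set of at least $(\frac12-10\eps)m$ violated equations in which each variable $v$ appears at most $d_v/2$ times.
\end{theorem}

\begin{proof}
Let $\Phi(\xi)$ be the sum of $(-1)^b\xi_u\xi_v\xi_w$ over all equations $u+v+w=b$. At a $\pm1$ vector, $\Phi$ counts satisfied equations minus violated ones, so it is at most $2\eps m$. Since $\Phi$ is odd and multilinear, $|\Phi(\xi)|\le2\eps m$ whenever all $\xi_v\in[-1,1]$.

Let $r_v$ be the number of equations containing $v$ that $\beta$ violates, and let $S=\{v:r_v>d_v/2\}$. Let $\phi(t)$ be the value of $\Phi$ when $\xi_v=t(-1)^{\beta_v}$ for $v\in S$ and $\xi_v=(-1)^{\beta_v}$ otherwise. This polynomial has degree at most three, so Markov's inequality for derivatives gives
\[
|\phi'(1)|\le9\max_{|t|\le1}|\phi(t)|\le18\eps m.
\]
But $\phi'(1)=\sum_{v\in S}(d_v-2r_v)$, and so $\sum_{v\in S}(r_v-d_v/2)\le9\eps m$. For each $v\in S$, mark $r_v-d_v/2$ violated equations that contain $v$. The unmarked violated equations form the required set.
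\end{proof}

\section{New Gadgets}

\subsection{Port Systems}

We pass through an intermediate problem. A \emph{port system} has $n$ \emph{cells}, each of which owns four \emph{ports}. The $4n$ ports are partitioned into \emph{checks} of size two or three, and each check has a right-hand side in $\F$. A port in a check of size three is a \emph{leg}, and no cell may own more than two legs. A cell is \emph{outer} if it owns a leg, and \emph{inner} otherwise.

A \emph{labeling} gives each port a value in $\F$. It satisfies a check if the values in the check add up to its right-hand side, and it is a \emph{solution} if it satisfies every check. Under a labeling, a cell is
\[
\begin{array}{rl}
\mbox{\emph{whole}} & \mbox{if its four values are equal,}\\
\mbox{\emph{split}} & \mbox{if exactly two of its values are 1,}\\
\mbox{\emph{broken}} & \mbox{if an odd number of its values are 1.}
\end{array}
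\]
One may think of a cell as a variable with four occurrences, which can be made to disagree at a price. For a fixed integer $K\ge1$, the \emph{weight} of a labeling $\sigma$ is
\[
\wt(\sigma)=(\mbox{number of split cells})+K\cdot(\mbox{number of broken cells}).
\]

The \emph{incidence graph} $\Gamma$ has a node for each cell and each check, and each port is an edge joining its cell to its check. Two numbers will appear in our estimates:
\[
\begin{array}{rl}
C & \mbox{: Three times the number of inner cells plus four times the number of outer cells.}\\
\nu & \mbox{: The largest number of edge-disjoint cycles in $\Gamma$.}
\end{array}
\]

\subsection{Enforcing Checks with Degree Parity}\label{graph}

Degrees in a tour are always even, so we first need to absorb the right-hand sides. Divide the ports of each cell into a \emph{first pair} and a \emph{second pair}, with all of its legs in the second pair. We construct a labeling $\tau$ that gives different values to the two ports of every pair, and violates at most $\nu$ checks.

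Consider the graph whose nodes are the checks and whose edges are the pairs. Choosing $\tau$ amounts to orienting each edge toward its port of value 1, and a check prescribes the parity of an in-degree. In each component, take a rooted spanning tree, orient the other edges arbitrarily, and then orient the tree edges from the leaves upward so that every check but the root is satisfied. All degrees are at least two, so every component contains a cycle. These cycles give edge-disjoint closed trails in $\Gamma$, so there are at most $\nu$ components, as needed. We call $\tau(p)$ the \emph{sign} of port $p$.

For each cell, let $h=0$ if it is inner and $h=\frac12$ if it is outer, so that $C$ is the sum of $3+2h$ over all cells. Give the ports of the first pair length $\frac12$, and those of the second pair length $\frac12+h$. Every leg then has length 1. The graph $G$ has a node for each port, along with the following parts (see figure~\ref{cell}).
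\begin{itemize}
\item \emph{Strands.} The two ports of each pair are joined by a path of $4n$ edges, each of length $1/(4n)$, through new nodes of degree two.
\item \emph{Sides.} In each cell, the two ports of sign 0 are joined by an edge of length $h$, and so are the two ports of sign 1.
\item \emph{Links.} The ports of a check of size two are joined by an edge whose length is the sum of their lengths. The ports of a check of size three are each joined to a new Steiner node, one for the check, by an edge of length 1.
\item \emph{Spokes.} One more node, the \emph{home}, is joined to every port by an edge of length $K+4$.
\end{itemize}
All nodes other than the Steiner nodes are cities. Note that each port meets exactly one link, and that every link has length at least 1.

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\foreach \y in {0,1.4}{
  \draw[very thick] (0,\y)--(4,\y);
  \foreach \x in {0.5,1,...,3.5} \fill (\x,\y) circle (1.6pt);
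  \fill (0,\y) circle (3pt); \fill (4,\y) circle (3pt);}
\draw (0,0)--node[right]{$h$}(0,1.4);
\draw (4,0)--node[left]{$h$}(4,1.4);
\draw[dashed] (-1,0)--node[below]{$\frac12$}(0,0);
\draw[dashed] (4,0)--node[below]{$\frac12$}(5,0);
\draw[dashed] (-2,1.4)--node[above]{$\frac12+h$}(0,1.4);
\draw[dashed] (4,1.4)--node[above]{$\frac12+h$}(6,1.4);
\node at (2,-0.4) {first pair};
\node at (2,1.8) {second pair};
\node at (-1.3,0.7) {sign 0};
\node at (5.3,0.7) {sign 1};
\end{tikzpicture}
\caption{A cell, with two strands of length 1, two sides, and its share of the links}
\label{cell}
\end{figure}

Forcing a tour onto an edge by subdividing it is a standard device \cite{PV,Lam}, and related uses of degree two nodes appear in \cite{CS}. When $h=0$, the cell is a pair of parallel forced edges, as used by Karpinski et al.\ \cite{KLS}. The legs have length 1 because, with shorter legs, a tour passing through a Steiner node could make a cheap detour into the third cell there. The sides compensate for this extra length.

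\subsection{Proving the Gadgets}

\begin{theorem}\label{gadget}
The graph $G$ can be built in polynomial time, and has these properties.
\begin{itemize}
\item[(a)] If a labeling with every cell whole violates $k$ checks, then $T\le C+5(K+4)(k+\nu)$.
\item[(b)] The port system has a solution of weight at most $T-C+K\nu+1$.
\end{itemize}
\end{theorem}

\begin{proof}
The construction is clearly polynomial. For (a), let $\sigma$ be the labeling, and call a port $p$ \emph{used} if $\sigma(p)+\tau(p)=1$. Each cell has two used ports, and they have the same sign. Take both strands of the cell and the side between its unused ports. This is a path of length $2+h$ that joins the used ports and visits all cities of the cell.

A check satisfied by both $\sigma$ and $\tau$ has zero or two used ports, and we take the links at those ports. The used ports of a cell have total length $1+h$, so the edges taken so far cost at most $C$. At most $k+\nu$ checks remain, and we take the spoke at each of their used ports, for at most $3(K+4)(k+\nu)$.

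Every node but the home now has degree zero or two, so the home has even degree as well. A component that contains a city but not the home is a cycle, and it traces a cycle of $\Gamma$. These cycles share no port, so there are at most $\nu$ of them. Joining each to the home by a doubled spoke costs at most $2(K+4)\nu$ and gives a tour.

For (b), start with a shortest tour. It misses at most one edge of each strand, since the cities between two missed edges would be cut off. Add two copies of each missed strand edge. As there are $2n$ strands, we get a tour $x$ of length at most $T+1$ that contains every strand. Write $x=y+2z$ as in (\ref{split}). The value of $y$ is constant along a strand. Thus a strand costs at least 1, and at least 2 if this value is zero.

Let $u(p)$ be the value of $y$ on the link at port $p$, and now call $p$ \emph{used} if $u(p)=1$. Every check has an even number of used ports, either because its two ports share a link, or because its Steiner node has even degree. So the labeling $\sigma=u+\tau$ violates the same checks as $\tau$. A cell is whole under $\sigma$ exactly when its used ports are the two ports of one sign.

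Choose a spanning tree of the support of $x$, directed away from the home. Charge each cell for
\begin{itemize}
\item the cost of $x$ on its strands, sides, and spokes,
\item the lengths of its used ports, and
\item the cost of $x$ on each link with $y_e=0$ that is a tree edge directed into one of its ports.
\end{itemize}
Nothing is charged twice, so the charges add up to at most $T+1$. A link of the third kind has $z_e\ge1$ and costs at least 2. We claim that each cell is charged at least $3+2h$ plus its contribution to $\wt(\sigma)$.

If $x$ contains a spoke of the cell, the charge is at least $K+4$, which is enough. Suppose that it does not. Let $t_1,t_2$ be the values of $y$ on the two strands, and $s_0,s_1$ its values on the two sides. At the port $p$ of pair $i$ and sign $j$, even degree says that $u(p)=t_i+s_j$ in $\F$. So the number of used ports is even, the cell is not broken, and there are five cases.
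\begin{itemize}
\item \emph{The two ports of one sign are used.} Then $s_0\ne s_1$. The strands cost at least 2, the sides at least $h$, and the ports $1+h$, for a total of at least $3+2h$.
\item \emph{All four ports are used.} The strands cost at least 2 and the ports $2+2h$.
\item \emph{Two ports of different pairs and different signs are used.} Then $t_1\ne t_2$ and $s_0\ne s_1$. The strands cost at least 3, the sides at least $h$, and the ports $1+h$.
\item \emph{No port is used.} Then $t_1=t_2=s_0=s_1$. The strands and sides cost at least $2+2h$ if this value is 1, and at least $4\ge2+2h$ if it is 0. The tree must enter the cell along a link with $y_e=0$, which adds at least 2.
\item \emph{The two ports of one pair are used.} Then $t_1\ne t_2$ and $s_0=s_1$. The strands cost at least 3 and the ports at least 1. The tree must enter the strand of the other pair. If it does so along a link, that link has $y_e=0$ and adds at least $2\ge2h$. If it does so along a side, then the two sides together are traversed a positive even number of times, which adds at least $2h$.
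\end{itemize}
In the first case the cell is whole. In the other four it is split, and the charge is at least $4+2h$. This proves the claim, and so $\wt(\sigma)\le T+1-C$.

Finally, change one value in each violated check. There are at most $\nu$ changes, and each affects one cell, raising the weight by at most $K$. The result is a solution.
\end{proof}

It remains to build port systems in which $\nu$ is small and NO instances have only heavy solutions. The next theorem records what is needed.

\begin{theorem}\label{gap}
Fix $K\ge1$ and $\gamma>0$. Suppose that for every sufficiently small $\eps$, a polynomial time reduction turns the instances of Theorem~\ref{hastad} into port systems such that
\begin{itemize}
\item[(i)] $n\ge1/\eps$ and $\nu\le\eps n$,
\item[(ii)] for a YES instance, some labeling with every cell whole violates at most $\eps n$ checks,
\item[(iii)] for a NO instance, every solution has weight at least $\gamma C$.
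\end{itemize}
Then approximating metric TSP within any constant factor below $1+\gamma$ is $NP$-hard. If the reduction is randomized and meets these conditions with probability at least $\frac23$, then such an approximation in polynomial time implies $NP=RP$.
\end{theorem}

\begin{proof}
By Theorem~\ref{gadget}, a YES instance gives $T\le C+10(K+4)\eps n$, and a NO instance gives $T\ge(1+\gamma)C-(K+1)\eps n$. Since $C\ge3n$, the ratio of these bounds tends to $1+\gamma$ as $\eps\to0$. For a small enough fixed $\eps$, the approximation therefore separates the two cases. With a randomized reduction we get $NP\subseteq BPP$, which is equivalent to $NP=RP$.
\end{proof}

In both of our reductions we set $g=\lceil4/\eps\rceil$, and call a cycle of $\Gamma$ \emph{short} if it passes through at most $g$ cells. Any other cycle has more than $2g$ ports, so an edge-disjoint family has at most $2n/g\le\eps n/2$ cycles that are not short. We also set $D=4^{2g+1}$, which exceeds the number of nodes within distance $2g$ of any node of $\Gamma$.

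\section{A New Inapproximability Bound}

\subsection{Building the Clouds}

Each variable will be replaced by a \emph{cloud} of cells. For a variable with $d$ occurrences and a large constant $M$, let $N=dM$. The cloud has $N$ inner cells, and $N$ outer cells with one leg each. Its legs are divided into $d$ \emph{bundles} of size $M$, one for each occurrence. The other $P=7N$ ports are \emph{internal}. A perfect matching groups them into checks of size two with right-hand side 0.

An amplifier in the sense of Berman and Karpinski \cite{BK} charges for every occurrence that disagrees with the majority. Because of Theorem~\ref{spread}, we only need to charge for disagreements within half of the bundles. There are at most $2^d$ ways to choose that half, a number that does not grow with $M$. Papadimitriou and Vempala \cite{PV} also gained by weakening expansion, in a different way. The proof below is a first moment calculation in the configuration model, in the manner of Bollob\'as \cite{Bol}.

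\begin{theorem}\label{cloud}
There is an absolute constant $K$ such that, for every even $d$, every $g$, and all sufficiently large $M$, some matching has the following properties.
\begin{itemize}
\item[(a)] The cloud contains at most $6^{g+1}$ short cycles.
\item[(b)] Let $\sigma$ be a labeling of the cloud that satisfies its checks of size two, and let $\beta$ be a most frequent value on the internal ports. If a union $U$ of at most $d/2$ bundles contains $k$ legs whose value is not $\beta$, then
\[
\wt(\sigma)\ln30\ \ge\ k\ln10-0.027N.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Choose the matching uniformly at random. A cycle through $j\le g$ cells is specified by an entry port and an exit port in each cell, which can be done in at most $(3P)^j$ ways. When $P\ge4g$, its $j$ checks are all present with probability at most $(2/P)^j$. The expected number of short cycles is thus less than $6^{g+1}/5$, and (a) fails with probability less than $\frac15$.

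For (b), complementing all values lets us assume that $\beta=0$, and enlarging $U$ lets us assume that it has exactly $d/2$ bundles. Define
\[
Z=\sum_U\sum_\sigma10^{k}\,30^{-\wt(\sigma)},
\]
where $\sigma$ ranges over the labelings that satisfy the checks of the matching and have at most $P/2$ ones on internal ports, and $k$ counts the ones of $\sigma$ in $U$. If $Z\le e^{0.027N}$, then each term obeys the same bound, which is (b).

Fix any labeling with $a\le P/2$ ones on internal ports, and let $\rho=\sqrt{a/(P-a)}\in[0,1]$. If $a$ is odd, it cannot satisfy the checks. If $a$ is even, it does so with probability
\begin{equation}\label{prob}
\binom{P/2}{a/2}\Big/\binom Pa\ \le\ \binom Pa^{-1/2}\ \le\ \sqrt{P+1}\;\frac{\rho^a}{(1+\rho^2)^{P/2}},
\end{equation}
where $0^0=1$. The first inequality is $\binom{P/2}{a/2}^2\le\binom Pa$. The second holds because $a$ is the mode of the binomial distribution with parameters $P$ and $a/P$, and so has probability at least $1/(P+1)$.

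Now hold $\rho$ fixed, and sum $10^k30^{-\wt(\sigma)}\rho^{(\text{internal ones of }\sigma)}$ over \emph{all} labelings of the cloud. This sum is a product with one factor for each cell. Leaving out the broken patterns, the factors are
\[
\begin{array}{ll}
W_1=1+\rho+0.1\rho^2+10\rho^3 & \mbox{for the $N/2$ outer cells whose leg is in $U$,}\\
W_2=1+0.1\rho+0.1\rho^2+\rho^3 & \mbox{for the other $N/2$ outer cells,}\\
W_3=1+0.2\rho^2+\rho^4 & \mbox{for the $N$ inner cells.}
\end{array}
\]
For example, the term $\rho$ of $W_1$ comes from the three split patterns with a one on the leg and on one internal port, each worth $10\rho/30$. Let $Q=W_1W_2W_3^2$. We claim that
\begin{equation}\label{poly}
Q(\rho)\le1.055\,(1+\rho^2)^7\qquad\mbox{for } 0\le\rho\le1.
\end{equation}
To see this, let
\[
\Delta(\rho)=1.055(1+\rho^2)^7-Q(\rho)-0.055(1-10\rho+10.5\rho^2)^2.
\]
Table~\ref{coef} lists its coefficients, and their partial sums $S_j$ are all nonnegative. Hence $\Delta(\rho)=\sum_{j<14}S_j(\rho^j-\rho^{j+1})+S_{14}\rho^{14}\ge0$ on $[0,1]$, which proves (\ref{poly}).

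The eight broken patterns of a cell add at most $80\cdot30^{-K}$ to its factor. Since $\ln1.055<0.0536$, we can fix $K$ so that, with these patterns included, (\ref{poly}) holds with $e^{0.0538}$ in place of $1.055$. Using (\ref{prob}) with $P/2=7(N/2)$, and summing over $U$ and $a$, we get
\[
\mathbb{E}[Z]\le2^d(P+1)^{3/2}e^{0.0269N}.
\]
So the probability that $Z>e^{0.027N}$ tends to zero as $M$ grows, and some matching satisfies both (a) and (b).
\end{proof}

\begin{table}[ht]
\centering
\caption{Exact coefficients of $\rho^j$ for inequality (\ref{poly})}
\label{coef}
\smallskip
\begin{tabular}{rrrr@{\qquad}rrrr}
\hline
$j$ & $Q$ & $\Delta$ & $S_j$ & $j$ & $Q$ & $\Delta$ & $S_j$\\
\hline
0 & 1 & 0 & 0 & 8 & 9.2204 & 27.7046 & 33.43245\\
1 & 1.1 & 0 & 0 & 9 & 7.788 & $-7.788$ & 25.64445\\
2 & 0.7 & 0.03 & 0.03 & 10 & 21.504 & 0.651 & 26.29545\\
3 & 11.55 & 0 & 0.03 & 11 & 11.55 & $-11.55$ & 14.74545\\
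4 & 4.17 & 11.92125 & 11.95125 & 12 & 6.01 & 1.375 & 16.12045\\
5 & 7.788 & $-7.788$ & 4.16325 & 13 & 1.1 & $-1.1$ & 15.02045\\
6 & 11.816 & 25.109 & 29.27225 & 14 & 10 & $-8.945$ & 6.07545\\
7 & 23.5444 & $-23.5444$ & 5.72785 & & & &\\
\hline
\end{tabular}
\end{table}

\subsection{Proving the Bound}

\begin{theorem}\label{main}
It is $NP$-hard to approximate metric TSP within a factor of $68/67$.
\end{theorem}

\begin{proof}
Take $K$ from Theorem~\ref{cloud}. Given $\eps$, which determines $B$, $g$, and $D$, choose a constant $M\ge1/\eps$ large enough for that theorem to apply to every even $d\le B$. Only finitely many clouds are needed, so they can be built into a deterministic reduction.

Give each variable $v$ a cloud with $d=d_v$. Each equation then has three bundles, one in the cloud of each of its variables. Group their legs into $M$ checks, each with one leg from each bundle and with the right-hand side of the equation. Since $\sum_vd_v=3m$, we have
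\[
n=6mM,\qquad C=21mM.
\]

We do the grouping greedily. While the bundles of an equation each have more than $2D$ free legs, we can pick one from each so that their cells are at pairwise distance more than $2g$ in the current incidence graph. The new check lies on no short cycle. When this has been done for all equations, group the remaining legs arbitrarily. Every short cycle lies within a cloud or uses one of these remaining legs, and so
\[
\nu\le3m\cdot6^{g+1}+6mD+\eps n/2.
\]
This is at most $\eps n$ for large $M$, giving condition (i) of Theorem~\ref{gap}.

For a YES instance, give every port in the cloud of $v$ the value of $v$ in a good assignment. All cells are whole, and at most $\eps mM\le\eps n$ checks are violated. This is condition (ii).

For a NO instance, let $\sigma$ be a solution, and let $\beta_v$ be a most frequent value on the internal ports of the cloud of $v$. Apply Theorem~\ref{spread} to $\beta$. Let $U_v$ be the union of the bundles of $v$ that belong to the resulting equations, and let $k_v$ count the legs in $U_v$ whose value is not $\beta_v$. Each of these equations is violated by $\beta$, while its $M$ checks are satisfied by $\sigma$. So each of these checks has a leg that is counted by some $k_v$, and $\sum_vk_v\ge(\frac12-10\eps)mM$. Each $U_v$ has at most $d_v/2$ bundles, so we may add the inequalities of Theorem~\ref{cloud}(b) over all clouds:
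\[
\wt(\sigma)\ \ge\ \frac{(\frac12-10\eps)\ln10-0.081}{\ln30}\;mM.
\]
At $\eps=0$ the fraction exceeds $0.3146$. For small $\eps$, condition (iii) therefore holds with $\gamma=0.314/21>1/67$.
\end{proof}

\section{Replacing Amplifiers with Random Wiring}

The soundness argument above allows the legs of the bundles to be grouped in the worst possible way. If they are wired at random, we can instead compare the number of light labelings with the chance that a given one is a solution. Trevisan \cite{Tre} used sampling and a union bound in this way to obtain hard instances of bounded degree. For our purposes it means that a cloud can be a simple ring.

\begin{theorem}\label{random}
Unless $NP=RP$, no polynomial time algorithm approximates metric TSP within a factor of $38/37$.
\end{theorem}

\begin{proof}
Let $M\ge1/\eps$ be a large constant. For each variable $v$, arrange $d_vM/2$ outer cells in a ring. Each cell has a left port, a right port, and two legs. Its right port forms a check with the left port of the next cell, with right-hand side 0. Make $M$ checks of size three for each equation, each with the same right-hand side and with one \emph{slot} for each of its variables. Independently for each $v$, put its $d_vM$ legs into its $d_vM$ slots by a uniformly random bijection. Then
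\[
n=\tfrac32mM,\qquad C=4n.
\]
Condition (ii) of Theorem~\ref{gap} holds as in the previous proof.

For condition (i), take $M>g$, so that every short cycle uses legs. Explore $\Gamma$ to distance $2g$ from a fixed cell, revealing the bijections as needed. There are at most $4D$ such steps, each uniform among at least $M-4D$ choices. If the cell lies on a short cycle, consider the last leg of that cycle to be revealed. That step leads to a check already seen, or to a cell within $g$ places along its ring of a cell already seen. The number of such choices is bounded in terms of $g$. So the cell lies on a short cycle with probability $O_g(1/M)$. For large $M$, with probability at least $0.9$, at most $\eps n/4$ cells lie on short cycles. A cell lies on at most two edge-disjoint cycles, and so $\nu\le\eps n$ in this event.

For condition (iii), take a NO instance. Let $\mathcal L$ be the set of labelings that satisfy the ring checks. It does not depend on the bijections. Given the value on the left port of a cell, one way to label the other three ports leaves the cell whole, three split it, and four break it. Going around each of the at most $3m$ rings, we get
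\begin{equation}\label{count}
\sum_{\sigma\in\mathcal L}24^{-\wt(\sigma)}\le2^{3m}\left(\tfrac98+4\cdot24^{-K}\right)^n.
\end{equation}

Fix $\sigma\in\mathcal L$, and let $\mu_v$ be the fraction of ones on the legs of $v$. Suppose first that each slot of $v$ independently receives a one with probability $\mu_v$. The checks of size three are then satisfied independently, those of equation $i$ with some probability $\pi_i$. Since the variables of an equation are distinct, $\sum_i\pi_i$ is the expected number of equations satisfied by a random assignment with these marginals. So the average of the $\pi_i$ is at most $\frac12+\eps$, and by the inequality of arithmetic and geometric means, all of these checks hold with probability at most $(\frac12+\eps)^{mM}$.

The true distribution of slot values is this one, conditioned on each $v$ receiving exactly $\mu_vd_vM$ ones. That count is the mode of its binomial distribution, so the condition has probability at least $(BM+1)^{-3m}$. Hence $\sigma$ is a solution with probability at most $(BM+1)^{3m}(\frac12+\eps)^{2n/3}$. By (\ref{count}) and $3m=2n/M$, the probability that some solution has weight at most $0.1082n$ is at most
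\[
\left[(2BM+2)^{2/M}\cdot24^{0.1082}\left(\tfrac98+4\cdot24^{-K}\right)\left(\tfrac12+\eps\right)^{2/3}\right]^n.
\]
Now $0.1082\ln24<0.3439$, while $\frac23\ln2-\ln\frac98>0.3443$. So for a large absolute constant $K$, all small $\eps$, and $M$ large in terms of $\eps$, the bracket is at most $e^{-0.0002}$ and the probability is below $0.1$. Theorem~\ref{gap} applies with $\gamma=0.1082/4>1/37$.
\end{proof}

\section{A Note Concerning Related Problems}

Every metric instance is also an instance of the asymmetric TSP, so Theorems~\ref{main} and~\ref{random} hold there too. The best earlier bound we know of for that problem is $75/74$ \cite{KLS}. Both theorems also hold for the Graphical TSP with edge lengths, by taking the complete graph on the cities, and for the path version of the metric TSP, by placing both endpoints at the home.

These results do not determine the approximation threshold of the metric TSP, and a wide gap remains between $38/37$ and the ratios near $3/2$ that algorithms achieve. We also do not know how to remove the randomness from Theorem~\ref{random}. The random choices in Theorem~\ref{cloud} concern a cloud of constant size and can be made once for all instances, whereas the union bound in Theorem~\ref{random} ranges over labelings of the entire system.

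\end{document}
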